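\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bPic}{\operatorname{\mathbf{Pic}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ev}{\operatorname{Ev}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ur}{\mathrm{ur}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{notn}[lem]{Notation}
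\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Franchetta curves and twists of Prym varieties]
{Franchetta curves over global fields and twists of Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a twisting lemma for abelian varieties with a non-principal
polarization, and apply it to Prym varieties of double covers of genus one
curves. We deduce that over every infinite finitely generated field of
characteristic different from $2$, and in particular over $\QQ$, there are
curves of every genus $g\geq 2$ whose only rational divisor classes are the
multiples of the canonical class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a curve of genus $g\geq 2$ over a field $K$. The canonical bundle
$\omega_C$ is always defined over $K$, so the index of $C$, that is, the
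greatest common divisor of the degrees of its closed points, divides $2g-2$.
Over a field such as $\QQ$, must $C$ carry any line bundle other than the
powers of $\omega_C$? To avoid them, one needs the index to be exactly
$2g-2$, and one needs every line bundle of degree $0$ to be trivial. These two
requirements have been studied separately. Clark \cite{Cl2} showed that over
any number field each divisor of $g-1$ is the index of a curve of genus $g$,
and that $2g-2$ occurs over some finite extension; Sharif \cite{Sh} realized
the indices not divisible by $4$, with prescribed period, over suitable number
fields. Jacobians of rank $0$ were constructed over every number field by
Mazur and Rubin \cite{MR} in genus one, and the work of Yu \cite{Yu} and of
Gajovi\'c and Park \cite{GP} gives them in every genus. However, these last
curves are hyperelliptic, and have index at most $2$. Our results imply that
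both requirements can be met at once.

\begin{cor}\label{cor:main}
For every $g\geq 2$ there are infinitely many curves $C$ of genus $g$ over
$\QQ$, pairwise non-isomorphic over $\overline{\QQ}$, such that
\begin{enumerate}
\item every divisor on $C$ is linearly equivalent to a multiple of the
canonical divisor, so that the index and the gonality of $C$ over $\QQ$ are
both $2g-2$;
\item the canonical ring $\bigoplus_{k\geq 0}H^0(C,\omega_C^{\otimes k})$ is a
unique factorization domain.
\end{enumerate}
\end{cor}

Behavior of this kind is familiar from the moduli space $\cM_g$.
Franchetta \cite{Fr} conjectured that the Picard group of the generic curve,
which is defined over the function field of $\cM_g$, is generated by the
canonical bundle. Arbarello and Cornalba \cite{AC} proved this over the complex
numbers, using Harer's computation of the second homology of the mapping class
group. The strong Franchetta conjecture makes the same assertion for the larger
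group $\bPic_C(K)$ of rational points of the Picard scheme. It was proved by
Mestrano \cite{Me} and Kouvidakis \cite{Ko} over the complex numbers, and by
Schr\"oer \cite{Sc} in all characteristics. Schr\"oer also took up the question
of how special a curve with this property can be. Over an uncountable ground
field he found many nonclosed points of $\cM_g$, with closure of dimension at
most $2$, for which the statement holds up to torsion, and he asked for curves
of maximal index over fields of small transcendence degree \cite[\S 7]{Sc}. We
show that away from characteristic $2$ the full property already occurs over
global fields. Finite fields must be excluded, since curves over them have
index $1$.

\begin{thm}\label{thm:main}
Let $K$ be an infinite finitely generated field of characteristic different
from $2$, and let $g\geq 2$. There are infinitely many curves $C$ of genus $g$
over $K$, pairwise geometrically non-isomorphic, with
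$$\bPic_C(K)=\ZZ\cdot\omega_C.$$
More generally, for every positive integer $r$ dividing $g-1$, there are
infinitely many such curves for which $\bPic_C(K)$ is generated by a line
bundle $\Theta$ with $\Theta^{\otimes r}\cong\omega_C$.
\end{thm}

To our knowledge, the first assertion was not previously known in every genus
over any number field. It cannot be obtained by specializing the generic curve
in the usual way. For large $g$ the space $\cM_g$ is not unirational
\cite{HM,EH}, and even over a rational base N\'eron's specialization theorem
bounds Mordell--Weil groups only from below. Nor can it be obtained from local
obstructions to the existence of divisor classes of a given degree: every curve
of genus $g$ has a rational class of degree $g-1$ over every completion of a
number field (see Remark \ref{rem:sha}).

Instead, we take $C$ to be a double cover of a genus one curve $Y$ whose
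rational divisor classes are the multiples of one line bundle, and we twist the
cover until its Prym variety has no nonzero rational points. Every rational
class on $C$ is then fixed by the covering involution, and the Galois action on
the branch points forces it to come from $Y$. The difficulty is that the Prym
variety is not principally polarized in general, and its $2$-torsion is then a
reducible Galois module. We handle this by factoring multiplication by $2$ into
two symmetric isogenies whose Selmer groups can be decreased independently.
This argument is given for general abelian varieties in \S\ref{sec:twist}. In
\S\ref{sec:covers} we check that it applies to suitable double covers, and in
\S\ref{sec:apps} we construct such covers and prove Theorem \ref{thm:main} and
Corollary \ref{cor:main}. The intermediate result on double covers holds for
more general $Y$, and we fix some conventions in order to state it.

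\begin{itemize}
\item A \emph{curve} is smooth, projective and geometrically connected.
We write divisor classes additively.
\item For a curve $C$ over $K$, the group $\bPic_C(K)$ consists of the
Galois-invariant divisor classes over a separable closure $K^s$. There is an
exact sequence
$$0\to\Pic(C)\to\bPic_C(K)\to\Br(K),$$
and we call the image of a class in $\Br(K)$ its \emph{obstruction}.
Obstructions are killed by the index of $C$.
\item If $L$ is a line bundle of degree $n\geq 1$ on a genus one curve $Y$, and
$s\in H^0(Y,2L)$ has $2n$ distinct geometric zeros, then $\pi\colon C_s\to Y$
denotes the double cover $y^2=s$. It has genus $n+1$, and
$\omega_{C_s}\cong\pi^*L$.
\end{itemize}

In Definition \ref{def:well} we say what it means for $s$ to be \emph{well
branched}. Essentially, the Galois group of the zeros of $s$ must be large, and
$C_s$ must have two places of very mild bad reduction.

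\begin{thm}\label{thm:covers}
Let $K$ be a global field of characteristic different from $2$, and let $Y$,
$L$ and $s$ be as above, with $s$ well branched. Then there exists
$c\in K^\times$ such that
$$\bPic_{C_{cs}}(K)=\pi^*\bPic_Y(K).$$
Given an abelian variety $B$ over $K$, we may choose $c$ so that, in addition,
there is no nonzero homomorphism from $B$ to the Prym variety of $C_{cs}\to Y$.
\end{thm}

Several of our tools are due to others. Mazur and Rubin \cite{MR} introduced,
for elliptic curves, the method of lowering a Selmer group by twisting at one
prime, together with the use of auxiliary primes with no local $2$-torsion and
of a multiplicative place to remove parity obstructions. Versions for
hyperelliptic Jacobians appear in \cite{Yu,CSS}. Double covers of genus one
curves were used to prescribe the index by Clark \cite{Cl2}, following a
suggestion of Poonen, and the construction of genus one curves by global
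duality follows \cite{Cl1,CL}. The description of the Prym variety is
Mumford's \cite{Mu}.

\section{A twisting lemma}\label{sec:twist}

This section gives a criterion for an abelian variety to have a quadratic twist
with trivial Mordell--Weil group. Throughout, $K$ is a global field of
characteristic different from $2$, with absolute Galois group $G_K$. A place is
\emph{odd} if it is finite with odd residue characteristic.

Fix an abelian variety $A=A_1$ over $K$ with dual $A_2$, and symmetric
isogenies
$$\lambda_1\colon A_1\to A_2,\qquad \lambda_2\colon A_2\to A_1,
\qquad\text{with }\lambda_2\lambda_1=2.$$
Then also $\lambda_1\lambda_2=2$. The kernel $M_i$ of $\lambda_i$ is a finite
$\FF_2[G_K]$-module, with a nondegenerate Weil pairing $M_i\times M_i\to\mu_2$.
For $c\in K^\times$, the quadratic twist $A^c$ carries isogenies of the same
kind, whose kernels and pairings are canonically identified with those for $A$.

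We call $\sigma\in G_K$ \emph{neutral} if it fixes no nonzero vector of
$M_1\oplus M_2$, and \emph{of type $i$} if its fixed space is a line contained
in $M_i$. We call an odd place $v$ \emph{flexible} if $A_1(K_v^{\ur})$ and
$A_2(K_v^{\ur})$ are $2$-divisible.

\begin{lem}\label{lem:twist}
Let $\Sigma$ be a finite set of flexible places, and suppose that the following
hold.
\begin{enumerate}
\item For $i=1,2$, and for every cocycle $\xi$ representing a nonzero class in
$H^1(K,M_i)$, there is an element $\sigma$ of type $i$ with
$\xi(\sigma)\notin(\sigma-1)M_i$.
\item Every character $G_K\to\{\pm1\}$ which is unramified on $\Sigma$ and
trivial on all neutral elements is trivial.
\end{enumerate}
Then for any abelian variety $B$ over $K$ there exists $c\in K^\times$, with
even valuation at each place of $\Sigma$, such that $A^c(K)=0$ and
$\Hom_K(B,A^c)=0$.
\end{lem}

Condition (1) lets us find a prime at which to twist, and condition (2) lets us
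twist there without affecting anything else. Both conditions, and the
flexibility of the places in $\Sigma$, are preserved when we twist by an
element with even valuations on $\Sigma$. Proposition \ref{prop:criteria} below
explains how to check them.

\begin{notn}
Let $\cS_i(A)\subseteq H^1(K,M_i)$ be the group of classes which are unramified
at each $v\in\Sigma$, and which lie in the image of the local Kummer map for
$\lambda_i$ at each $v\notin\Sigma$.
\end{notn}

We use the following standard facts about these local conditions; see
\cite[Chapter I]{Mi}. At an odd place of good reduction, the Kummer image is
the unramified subgroup. Consequently $\cS_i(A)$ is finite. Each local
condition is isotropic for the cup product pairing on $H^1(K_v,M_i)$, and this
pairing is nondegenerate. If $M_i$ is unramified at an odd place $v$, with
Frobenius $\sigma$, then
\begin{equation}\label{eq:dim}
H^1_{\ur}(K_v,M_i)=M_i/(\sigma-1)M_i,\qquad
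\dim H^1(K_v,M_i)=2\dim M_i^\sigma.
\end{equation}
Finally, at a flexible place both $\lambda_1$ and $\lambda_2$ are surjective on
$K_v^{\ur}$-points, so the Kummer image consists of unramified classes. Thus
$\cS_i(A)$ contains the usual Selmer group of $\lambda_i$.

\begin{proof}[Proof of Lemma \ref{lem:twist}]
The main step is Proposition \ref{prop:drop} below. Choose an odd place
$w_1\notin\Sigma$ at which $A$ and $B$ have good reduction, and let $\ell$ be
its residue characteristic. Choose a second odd place $w_2\notin\Sigma$ at
which the Galois module $A[\ell](K^s)$ is unramified. We first twist by an
element with odd valuation at $w_1$ and $w_2$ and even valuation on $\Sigma$.
We then apply Proposition \ref{prop:drop} repeatedly, always including $w_1$
and $w_2$ in $S$. After finitely many steps we obtain $c$, with odd valuation
at $w_1$ and $w_2$ and even valuation on $\Sigma$, such that
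$\cS_1(A^c)=\cS_2(A^c)=0$.

Both twisted isogenies are now surjective on $K$-points, so $A^c(K)$ is
$2$-divisible. By the Mordell--Weil theorem it is finite of odd order. An
element $\tau$ of inertia at $w_1$ with $\tau\sqrt c=-\sqrt c$ acts as $-1$ on
the torsion of $A^c$ of order prime to $\ell$, and a similar element at $w_2$
acts as $-1$ on $A^c[\ell](K^s)$. Hence $A^c(K)=0$. Since $\tau$ acts trivially
on the Tate module $T_2B$ and as $-1$ on $T_2A^c$, we also have
$\Hom_K(B,A^c)=0$.
\end{proof}

\begin{prop}\label{prop:choose}
Assume condition (2) of Lemma \ref{lem:twist}. Let $S$ be a finite set of
places containing $\Sigma$, the places which are not odd, and the places of bad
reduction of $A$. Given $w\notin S$, there exists $c\in K^\times$ such that
\begin{enumerate}
\item $c$ is a square at each place of $S\smallsetminus\Sigma$, and has even
valuation at each place of $\Sigma$;
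\item $c$ has odd valuation at $w$;
\item every other place at which $c$ has odd valuation has neutral Frobenius.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a modulus $\mathfrak m$ supported on $S\smallsetminus\Sigma$ such that
elements congruent to $1$ modulo $\mathfrak m$ are squares at all of those
places. Let $R$ be the quotient of the ray class group of modulus $\mathfrak m$
by its subgroup of doubles. By class field theory, a character of $R$ is a
quadratic character of $G_K$, unramified on $\Sigma$. If it is trivial on all
places outside $S\cup\{w\}$ with neutral Frobenius, then by the Chebotarev
density theorem it is trivial on all neutral elements, and so it is trivial.
These places therefore generate $R$. We obtain a relation
$$w+w_1'+\dots+w_k'+2\mathfrak a=\operatorname{div}(c),
\qquad c\equiv 1\pmod{\mathfrak m},$$
in which the $w_j'$ are such places and $\mathfrak a$ is prime to
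$\mathfrak m$. This $c$ has the stated properties.
\end{proof}

\begin{prop}\label{prop:drop}
Assume both conditions of Lemma \ref{lem:twist}. Let $\{i,j\}=\{1,2\}$, and
suppose $\cS_i(A)\neq0$. For any finite set of places $S$ there exists
$c\in K^\times$, which is a square on $S\smallsetminus\Sigma$ and has even
valuation on $\Sigma$, such that
$$\cS_i(A^c)\subsetneq\cS_i(A)\qquad\text{and}\qquad\cS_j(A^c)=\cS_j(A).$$
\end{prop}

\begin{proof}
Enlarge $S$ so that Proposition \ref{prop:choose} applies, and fix a nonzero
$\xi\in\cS_i(A)$. By condition (1), the Chebotarev density theorem and
\eqref{eq:dim}, there is a place $w\notin S$ whose Frobenius $\sigma$ has type
$i$, and at which the localization $\xi_w$ is nonzero. Choose $c$ as in
Proposition \ref{prop:choose}.

The local conditions for $A$ and $A^c$ agree at every $v\neq w$. On $\Sigma$
this holds by definition, and on $S\smallsetminus\Sigma$ it holds because $c$
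is a square. If $v\notin S$ and $c$ has even valuation at $v$, both conditions
are the unramified one. At the remaining places $v\neq w$ the local cohomology
groups vanish, by \eqref{eq:dim}. We also have $H^1(K_w,M_j)=0$, and therefore
$\cS_j(A^c)=\cS_j(A)$.

Now let $\xi'\in\cS_i(A^c)$. The local invariants of $\xi\cup\xi'$ sum to zero,
and they vanish away from $w$ by isotropy. Hence $\xi_w\cup\xi'_w=0$. The space
$H^1(K_w,M_i)$ has dimension $2$, and $\xi_w$ spans its unramified line, which
is its own annihilator. It follows that $\xi'_w$ is unramified.

We claim that $\xi'_w=0$. This class is the Kummer image of a point
$y\in A_j^c(K_w)$. That group is the product of a finite $2$-group and a
$2$-divisible group, and the second factor lies in the image of $\lambda_i$. We
may therefore assume that $y$ has $2$-power order. Let $\tau$ be an element of
inertia at $w$ with $\tau\sqrt c=-\sqrt c$. It acts as $-1$ on the $2$-power
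torsion of $A_1^c$ and $A_2^c$. If $\lambda_ix=y$, then
$$\xi'_w(\tau)=\tau x-x=-2x=-\lambda_jy.$$
Since $\xi'_w$ is unramified and inertia acts trivially on $M_i$, we get
$\lambda_jy=0$. Thus $y\in M_j^\sigma=0$, proving the claim.

We have shown that $\cS_i(A^c)$ consists of elements of $\cS_i(A)$ which vanish
at $w$. In particular it does not contain $\xi$.
\end{proof}

\begin{prop}\label{prop:criteria}
Suppose that $G_K$ acts on $M_1\oplus M_2$ through the Galois group $G$ of a
finite Galois extension $F/K$.
\begin{enumerate}
\item Condition (1) of Lemma \ref{lem:twist} holds for $i$ if $M_i$ is simple
and $G$ has an element $\sigma$ of type $i$ such that
$H^1(G,M_i)\to H^1(\langle\sigma\rangle,M_i)$ is injective.
\item Condition (2) holds if $G$ has a neutral element, and is generated by its
neutral elements and the inertia groups above $\Sigma$.
\item An odd place $v$ is flexible if $A$ has semistable reduction of toric
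rank one at $v$, and inertia acts nontrivially on $A[2]$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), let $\xi$ represent a nonzero class. If $\xi$ vanishes on $G_F$, it is
inflated from $G$, and any lift of $\sigma$ will do. Otherwise $\xi|_{G_F}$ is
a homomorphism whose image is a nonzero submodule, hence all of $M_i$. Then
$\xi$ takes every value on the set of lifts of $\sigma$, while
$(\sigma-1)M_i\neq M_i$.

For (2), a character which is trivial on all neutral elements is trivial on a
coset of $G_F$. It therefore factors through $G$, and the assertion follows.

For (3), inertia acts on $T_2A$ through a procyclic group, with a generator
acting as $1+N$ for some $N$ of rank one \cite[Expos\'e IX]{SGA}. By hypothesis
$N$ is nonzero modulo $2$, so the kernel of $N$ on $A[2^\infty]$ is divisible.
This kernel is the $2$-power torsion of $A(K_v^{\ur})$. Now $A(K_v^{\ur})$ is
an extension of the finite component group $\Phi$ of the N\'eron model by a
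$2$-divisible group, so its $2$-power torsion surjects onto that of $\Phi$.
Hence $\Phi$ has odd order, and $A(K_v^{\ur})$ is $2$-divisible. The dual
abelian variety satisfies the same hypotheses.
\end{proof}

The simplest case recovers a result of Mazur and Rubin \cite{MR}, in the form
in which we will need it.

\begin{cor}\label{cor:elliptic}
Let $E$ be the elliptic curve $y^2=f(t)$, where $f$ is an irreducible monic
cubic which is integral at an odd place $v_0$ and whose discriminant has
valuation $1$ there. For any abelian variety $B$ over $K$ there exists
$c\in K^\times$, a unit at $v_0$, with $E^c(K)=0$ and $\Hom_K(B,E^c)=0$.
\end{cor}

\begin{proof}
Take $\lambda_1=2$, $\lambda_2=1$ and $\Sigma=\{v_0\}$, so that $M_1=E[2]$ and
$M_2=0$. The reduction at $v_0$ is multiplicative, and inertia acts on the
roots of $f$ through a transposition. Thus $v_0$ is flexible and $G=S_3$.
Transpositions have type $1$, and $3$-cycles are neutral. Moreover
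$H^1(S_3,E[2])=0$, since $S_3$ has a normal subgroup of odd order with no
nonzero invariants. Proposition \ref{prop:criteria} and Lemma \ref{lem:twist}
now apply, and we can multiply $c$ by a square to make it a unit at $v_0$.
\end{proof}

\section{Picard groups of double covers by twisting}\label{sec:covers}

We now apply Lemma \ref{lem:twist} to Prym varieties. We keep the global field
$K$, and fix a genus one curve $Y$ over $K$ with Jacobian $E$, a line bundle
$L$ on $Y$ of degree $n\geq1$, and a section $s\in H^0(Y,2L)$ whose zeros form
a set $Z\subseteq Y(K^s)$ of size $2n$.

\subsection{Definitions}

\begin{notn}
Write $C=C_s$, with covering involution $\iota$ and Jacobian $J$. For
$T\subseteq Z$, let $R_T$ be the sum of the ramification points lying over $T$.
For a finite set $X$, let $\Ev(X)$ be the $\FF_2$-vector space of subsets of
$X$ of even size, and set
$$W=\Ev(Z)/\{\emptyset,Z\}.$$
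The \emph{Prym variety} $A$ is the kernel of $\Nm\colon J\to E$.
\end{notn}

The following description goes back to Mumford \cite{Mu}.

\begin{prop}\label{prop:prym}
\hfill
\begin{enumerate}
\item Over $K^s$, the map $\pi^*$ is injective on divisor classes. Every
$\iota$-invariant class on $C$ has the form $\pi^*N+R_T$, and the class
determines $T$ up to complement.
\item The group $A$ is an abelian variety, and $J$ is isogenous to $E\times A$.
There are symmetric isogenies $\lambda_1,\lambda_2$ as in \S\ref{sec:twist},
with kernels $M_1\cong E[2]$ and $M_2\cong W$.
\item For $c\in K^\times$, the Prym variety of $C_{cs}$ is $A^c$.
\end{enumerate}
\end{prop}

\begin{proof}
An $\iota$-invariant line bundle has exactly two linearizations, and they
differ by a sign. A linearized bundle is a pullback precisely when $\iota$ acts
trivially on its fibers at the ramification points, and it then determines the
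bundle on $Y$. If $T$ records the points at which $\iota$ acts by $-1$, then
subtracting $R_T$ gives a pullback. Changing the sign replaces $T$ by its
complement. Since $Z$ is nonempty, (1) follows.

The norm is dual to the embedding $\pi^*\colon E\to J$, so $A$ is an abelian
variety with dual $J/\pi^*E$. Let $\lambda_1$ be the composition
$A\to J\to J/\pi^*E$. This is the polarization induced from $J$, and its kernel
is $\pi^*E[2]$ because $\Nm\circ\pi^*=2$. Let $\lambda_2\colon J/\pi^*E\to A$
be induced by $1-\iota$. Since $1+\iota=\pi^*\circ\Nm$, the involution acts as
$-1$ on $A$. Hence $\lambda_2\lambda_1=2$, and $\lambda_2$ is symmetric because
$\lambda_1$ is. Its kernel is $J^\iota/\pi^*E$, which is $W$ by (1). This
proves (2). Finally, $C_{cs}$ is the twist of $C$ by $\iota$, which gives (3).
\end{proof}

\begin{defn}\label{def:well}
Let $\Gamma$ be the image of $G_K$ in $\Sym(Z)$, and let $G$ be its image in
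$\GL(E[2])\times\Gamma=S_3\times\Gamma$. We say that $s$ is \emph{well
branched} if:
\begin{enumerate}
\item[(I)] for $n$ even, $\Gamma=\Sym(Z)$; for $n$ odd,
$\Gamma\cong S_n\wr S_2$ is the full stabilizer of a partition of $Z$ into two
sets $Z_1,Z_2$ of size $n$;
\item[(II)] $G=S_3\times\Gamma$;
\item[(III)] there is an odd place $v_0$ at which $A$ has semistable reduction
of toric rank one, and inertia acts trivially on $Z$ and through a
transposition on $E[2]$;
\item[(IV)] if $n\geq2$, there is an odd place $v_1$ at which $A$ has
semistable reduction of toric rank one, and inertia acts trivially on $E[2]$
and through a transposition on $Z$;
\item[(V)] if $n$ is odd, and $K'$ is the quadratic extension of $K$ over which
$Z_1$ is defined, then the class of the divisor $Z_1$ does not lie in
$\bPic_Y(K)+2\bPic_Y(K')$.
\end{enumerate}
\end{defn}

\begin{rem}
The distinction between even and odd $n$ is needed for our method. If $n\geq3$
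is odd and $\Gamma=\Sym(Z)$, the subsets of odd size, taken up to complement,
form a nontrivial torsor under $W$ on which every permutation has a fixed
point. Its class violates condition (1) of Lemma \ref{lem:twist}. The partition
in (I) makes this torsor trivial, and (V) ensures that the partition does not
produce a rational divisor class on $C$.
\end{rem}

\subsection{The Galois action}

We next check the hypotheses of the twisting lemma.

\begin{prop}\label{prop:group}
Suppose that $\Gamma$ is as in (I).
\begin{enumerate}
\item There is an element $\gamma_0\in\Gamma$ with $W^{\gamma_0}=0$, which
interchanges $Z_1$ and $Z_2$ if $n$ is odd.
\item If $n\geq2$, then $W$ is a simple $\Gamma$-module with $W^\Gamma=0$, and
there is an element $\gamma_1\in\Gamma$ such that $\dim W^{\gamma_1}=1$ and
$H^1(\Gamma,W)\to H^1(\langle\gamma_1\rangle,W)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
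If $n=1$ then $W=0$ and there is nothing to prove, so assume $n\geq2$.

First let $X$ be a set of odd size $k\geq3$. The $S_k$-module $\Ev(X)$ is
simple: a nonempty even subset $T$ is proper, so adding to $T$ its image under
a suitable transposition gives a set of size $2$, and such sets generate. A
$k$-cycle fixes no nonzero vector. Moreover
\begin{equation}\label{eq:h1}
H^1(S_k,\Ev(X))=0.
\end{equation}
Indeed, $\FF_2^X=\Ev(X)\oplus\FF_2$. By Shapiro's lemma
$H^1(S_k,\FF_2^X)=\Hom(S_{k-1},\FF_2)$ has order $2$, as does $H^1(S_k,\FF_2)$.

Suppose that $n$ is odd. Then $W=\Ev(Z_1)\oplus\Ev(Z_2)$. The summands are
non-isomorphic simple modules for $S_n\times S_n$ and are interchanged by
$\Gamma$, so $W$ is simple. Shapiro's lemma identifies $H^1(\Gamma,W)$ with
$H^1(S_n\times S_n,\Ev(Z_1))$. This vanishes by inflation-restriction, using
\eqref{eq:h1} and the fact that the first factor has no nonzero invariants.
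Take $\gamma_0$ to be a $2n$-cycle alternating between $Z_1$ and $Z_2$; its
square is an $n$-cycle on each half, and so fixes no nonzero vector. Take
$\gamma_1$ to be the product of an $(n-1)$-cycle on $Z_1$ and an $n$-cycle on
$Z_2$; its only nonzero fixed vector is the support of the $(n-1)$-cycle.

Suppose that $n$ is even. For $z\in Z$ we have
$W\cong\Ev(Z\smallsetminus\{z\})$ as a module for the stabilizer of $z$. Hence
$W$ is simple, and we may take $\gamma_0$ to be a $(2n-1)$-cycle. Take
$\gamma_1$ to be a $2n$-cycle. The only subsets which it sends to themselves or
to their complements are $\emptyset$, $Z$, and the two alternating subsets. All
of these have even size, so $\dim W^{\gamma_1}=1$.

It remains to show, for $n$ even, that $\gamma_1$ has no fixed point on a
nontrivial $\Gamma$-equivariant $W$-torsor $Q$. By \eqref{eq:h1}, the
stabilizer of a point of $Z$ has a fixed point on $Q$, so there is an
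equivariant map $z\mapsto q_z$ from $Z$ to $Q$. It extends to an affine map
$T\mapsto\sum_{z\in T}q_z$ on the subsets of odd size. The linear part is an
equivariant map $\Ev(Z)\to W$, which kills $Z$ because $W^\Gamma=0$. It is
nonzero, since otherwise all the $q_z$ would coincide and $Q$ would be trivial.
It therefore induces an automorphism of $W$, and $Q$ is isomorphic to the set
of odd subsets up to complement. We have just seen that $\gamma_1$ fixes none
of these.
\end{proof}

\begin{cor}\label{cor:hyp}
If $s$ is well branched, then $A$ satisfies the hypotheses of Lemma
\ref{lem:twist}, with $\Sigma=\{v_0,v_1\}$ if $n\geq2$ and $\Sigma=\{v_0\}$ if
$n=1$.
\end{cor}

\begin{proof}
We use Proposition \ref{prop:criteria}. The module $A[2]$ has $E[2]$ as a
submodule and $W$ as a quotient, and a transposition of $Z$ acts nontrivially
on $W$ when $n\geq2$. So the places of $\Sigma$ are flexible by (III) and (IV).

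Let $\rho\in S_3$ be a $3$-cycle and $\tau\in S_3$ a transposition. The element
$(\tau,\gamma_0)$ has type $1$, and $H^1(G,E[2])=0$ because the normal subgroup
generated by $(\rho,1)$ has odd order and no nonzero invariants. This gives
condition (1) for $i=1$. For $i=2$ the condition is vacuous if $n=1$. If
$n\geq2$, then $(\rho,\gamma_1)$ has type $2$. Inflation gives an isomorphism
$H^1(\Gamma,W)\cong H^1(G,W)$, since $\Hom(S_3,W^\Gamma)=0$, so Proposition
\ref{prop:group} supplies the required injectivity.

The element $(\rho,\gamma_0)$ is neutral. The inertia groups above $v_0$
generate $S_3\times1$. Those above $v_1$ generate $1\times\Gamma$ if $n$ is
even, and $1\times(S_n\times S_n)$ if $n\geq3$ is odd. For all odd $n$ the
element $\gamma_0$ interchanges $Z_1$ and $Z_2$. In every case these elements
together generate $G$, which gives condition (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
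By Corollary \ref{cor:hyp} and Lemma \ref{lem:twist}, we can choose $c$ with
$A^c(K)=0$ and $\Hom_K(B,A^c)=0$. Let $D\in\bPic_{C_{cs}}(K)$. The class
$D-\iota D$ has trivial norm, so it lies in $A^c(K)$ and is zero. By
Proposition \ref{prop:prym} we can write $D=\pi^*N+R_T$ over $K^s$, and the
unordered pair $\{T,Z\smallsetminus T\}$ is stable under $\Gamma$.

When $n\geq2$, a transposition which moves $T$ cannot send it to its
complement. Thus (I) implies that, after passing to the complement if
necessary, either $T=\emptyset$, or $n$ is odd and $T=Z_1$. The same is clear
when $n=1$. If $T=\emptyset$, then $N$ is Galois-invariant because $\pi^*$ is
injective, and $D\in\pi^*\bPic_Y(K)$. If $T=Z_1$, the same reasoning shows that
$N\in\bPic_Y(K')$. But then $Z_1=\Nm(D)-2N$ contradicts (V).
\end{proof}

\section{Applications over finitely generated fields}\label{sec:apps}

To deduce Theorem \ref{thm:main}, we need a genus one curve with cyclic Picard
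group, and a well branched section on it. In the next two propositions $K$ is
still a global field of characteristic different from $2$.

We will use the Cassels--Poitou--Tate sequence in the following form. For an
elliptic curve $E$ over $K$ and any $m\geq1$, local duality identifies
$H^1(K_v,E)[m]$ with the character group of $E(K_v)/mE(K_v)$ at each finite
place. The Selmer group $\Sel_m(E)$ is finite, and the resulting sequence
\begin{equation}\label{eq:cpt}
H^1(K,E)[m]\to\bigoplus_vH^1(K_v,E)[m]\to\Hom(\Sel_m(E),\QQ/\ZZ)
\end{equation}
is exact. See \cite[\S I.6]{Mi} when $m$ is prime to the characteristic, and
\cite{GT,Ce} in general.

\begin{prop}\label{prop:base}
Given $m\geq1$, an odd place $v_0$, and an abelian variety $B$ over $K$, there
is a genus one curve $Y$ over $K$, with Jacobian $E$, such that
\begin{enumerate}
\item $E$ has an equation $y^2=f(t)$ as in Corollary \ref{cor:elliptic}, and
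$\Hom_K(B,E)=0$;
\item $Y(K_{v_0})\neq\emptyset$;
\item $\bPic_Y(K)$ is generated by a line bundle $L_0$ of degree $m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varpi$ be a uniformizer at $v_0$. Choose a monic cubic which is close to
$(t^2-\varpi)(t-1)$ at $v_0$ and is Eisenstein at another place. Twisting as in
Corollary \ref{cor:elliptic}, we obtain $E$ satisfying (1), with $E(K)=0$.

Write $m=m'q$, where $m'$ is prime to the characteristic and $q$ is a power of
it; in characteristic $0$ take $q=1$. Choose an odd place $v\neq v_0$, prime to
$m'$, which splits completely in a finite Galois extension over which $E[m']$
is constant and all classes of $\Sel_{m'}(E)$ vanish. Then
$E(K_v)/m'E(K_v)\cong(\ZZ/m')^2$, and $\Sel_{m'}(E)$ maps to zero in this
group. If $q>1$ is a power of $p$, then $E(K_v)$ is the product of a finite
group and infinitely many copies of $\ZZ_p$ \cite[\S5.1]{CL}. It thus has
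infinitely many independent characters of order $q$. Two of them agree on the
finite group $\Sel_q(E)$, and their difference again has order $q$. In all
cases we obtain a character of $E(K_v)$ of order $m$ which is trivial on the
image of $\Sel_m(E)$.

By \eqref{eq:cpt} there is a torsor $Y$ under $E$, of order $m$ in $H^1(K,E)$,
which has points at all places other than $v$. The degree $d$ component of
$\bPic_Y$ has class $d[Y]$, and $E(K)=0$. Hence $\bPic_Y(K)$ is generated by a
class $L_0$ of degree $m$. The obstruction of $L_0$ vanishes at all places
other than $v$, so it is zero by the reciprocity law and the Hasse principle
for $\Br(K)$. Thus $L_0$ is a line bundle.
\end{proof}

For the branch divisor we use Hilbert's irreducibility theorem together with
weak approximation: given finitely many places of $K$, every separable Hilbert
subset of $K^d$ is dense in the product of the spaces $K_v^d$ \cite{Ge}.

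\begin{prop}\label{prop:branch}
In the situation of Proposition \ref{prop:base}, let $L=rL_0$ with $r\geq1$,
and set $n=rm$. If the residue field at $v_0$ has more than $18n^2$ elements,
then there is a well branched section $s\in H^0(Y,2L)$.
\end{prop}

\begin{proof}
We define a $K$-vector space $H$ of parameters for $s$, impose local conditions
on it at $v_0$ and $v_1$, and then specialize. Let $F_0=K(E[2])$, which has
Galois group $S_3$ over $K$.

If $n$ is even, let $H=H^0(Y,2L)$. If $n$ is odd, consider the separable cover
$$E\xrightarrow{\ 2\ }E\xrightarrow{\ t\ }\PP^1$$
of degree $8$. Choose $t_0\in K$ whose fiber is irreducible over $F_0$, and
which is close at $v_0$ to the $t$-coordinate of a point of $E(K_{v_0})$ whose
reduction is not $2$-torsion. Let $x_0=(t_0,\sqrt{f(t_0)})$ and $K'=K(x_0)$.
Then $K'$ is a quadratic extension, not contained in $F_0$, in which $v_0$
splits. The conjugate of $x_0$ is $-x_0$, and $x_0\notin2E(K')$. Set $x=mx_0$.
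Since $m$ is odd, $x\notin2E(K')$. Since $m$ kills obstructions, $x$ is the
class of a line bundle on $Y_{K'}$. Let $H=H^0(Y_{K'},L+x)$. The norm of $L+x$
from $K'$ to $K$ is isomorphic to $2L$, so each $u\in H$ has a norm
$s\in H^0(Y,2L)$, and we let $Z_1$ be the divisor of $u$.

Condition (V) holds for every such $u$. Indeed, suppose that $L+x=jL_0+2N$ with
$N\in\bPic_Y(K')$. Comparing degrees shows that $j-r$ is even, and then
$x\in2E(K')$, a contradiction.

We turn to the local conditions. If $n\geq2$, choose an odd place $v_1$ at
which the equation of $E$ has good reduction, $Y$ has a point, and the reduced
curve has more than $18n^2$ rational points. If $n$ is odd, we also require
$v_1$ to split in $K'$. Let $v$ be $v_0$ or $v_1$, and identify $Y$ with $E$
over $K_v$. The Weierstrass model $\cY$ over $\cO_v$ is regular, with
geometrically integral special fiber. Reduction gives a surjective homomorphism
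from $E(K_v)$ to the group $\Lambda$ of smooth rational points of that fiber,
and $|\Lambda|\geq18n^2$.

When $n$ is odd, an element of $H\otimes K_v$ is a pair of sections, of $L+x$
and of $L-x$, and $s$ is their product. Thus over $K_v$ we can take the divisor
of $s$ to be any rational divisor $z_1+\dots+z_{2n}$ satisfying
\begin{align*}
&z_1+\dots+z_{2n}=a&&\text{if $n$ is even,}\\
&z_1+\dots+z_n=a,\quad z_{n+1}+\dots+z_{2n}=a'&&\text{if $n$ is odd,}
\end{align*}
with each half rational in the second case. Here the sums are taken in the
group law, and $a,a'\in E(K_v)$ are fixed. We make the following choices.
\begin{itemize}
\item At $v_0$, the $z_i$ lie in $E(K_v)$ and have distinct reductions.
\item At $v_1$, the points $z_1$ and $z_2$ are distinct and conjugate over a
ramified quadratic extension, so that they have the same reduction. The other
$z_i$ lie in $E(K_v)$, and there are no further coincidences among the
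reductions.
\end{itemize}
If $n=1$, then $z_1-z_2=\pm2x_0$, and the reductions at $v_0$ are distinct by
our choice of $t_0$. If $n\geq2$, solve each equation for its last point. The
reductions of the other points are then arbitrary elements of $\Lambda$, where
at $v_1$ the common reduction of $z_1$ and $z_2$ counts as one variable. Each
unwanted coincidence is a linear equation in these variables, with some
coefficient equal to $\pm1$, $\pm2$ or $\pm3$. It therefore holds for at most a
proportion $9/|\Lambda|$ of the choices. There are fewer than $2n^2$ such
equations, so the required points exist.

Extend $L$ to $\cY$, and scale our local element so that $s$ extends to $\cY$
and does not vanish identically on the special fiber. When $n$ is odd, this is
done by scaling one of the two factors. Any element of $H$ which is
sufficiently close to the local one gives a section with the same reduction
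and, by Krasner's lemma, the same action of inertia on $Z$. The double cover
$y^2=s$ of $\cY$ then has a geometrically integral nodal special fiber. At
$v_0$ it has two nodes, lying over the node of the special fiber of $\cY$. At
$v_1$ it has one node, lying over the double zero of $s$. So $J$ has semistable
reduction of toric rank $2$ at $v_0$ and $1$ at $v_1$ \cite[Chapter 9]{BLR}.
The corresponding toric ranks for $E$ are $1$ and $0$. Since $J$ is isogenous
to $E\times A$, conditions (III) and (IV) hold.

It remains to arrange (I) and (II). Over $K^s$, the ordered divisors in a
complete linear system of degree $k$ on $Y$ form a variety isomorphic to
$E^{k-1}$. This variety is irreducible, so the zeros of the generic section
have Galois group $S_k$. The geometric Galois group of $Z$ over the generic
point of $H$ is therefore $S_{2n}$ if $n$ is even, and $S_n\times S_n$ if $n$
is odd. In the second case the constant extension $K'$ interchanges the two
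halves, and it is linearly disjoint from $F_0$. Hence (I) and (II) hold over
the function field of $H$. By Hilbert's irreducibility theorem with weak
approximation, they hold for some element of $H$ which also satisfies our local
conditions.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The field $K$ is a regular extension of a global field $K_0$. In characteristic
$0$, take $K_0$ to be the algebraic closure of $\QQ$ in $K$. In characteristic
$p$, take the algebraic closure in $K$ of $\FF_p(t_1)$, where $t_1$ belongs to
a separating transcendence basis. Write $K=K_0(V)$ with $V$ smooth and
geometrically connected, and let $B$ be the Albanese variety of $V$. Its
universal property implies that if $A'$ is an abelian variety over $K_0$ with
$\Hom_{K_0}(B,A')=0$, then every morphism from $V$ to a torsor under $A'$ is
constant; see \cite[Appendix A]{Wi}.

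Set $n=g-1$ and $m=n/r$, and choose an odd place $v_0$ of $K_0$ whose residue
field has more than $18n^2$ elements. Working over $K_0$, choose $Y$ and $L_0$
by Proposition \ref{prop:base}, then $s$ by Proposition \ref{prop:branch}, and
then $c$ by Theorem \ref{thm:covers}. The curve $C=C_{cs}$ has genus $g$. If
$\Theta=\pi^*L_0$, then $r\Theta=\pi^*L=\omega_C$ and
$$\bPic_C(K_0)=\pi^*\bPic_Y(K_0)=\ZZ\cdot\Theta.$$
The Jacobian of $C$ is isogenous to $E\times A^c$, so it receives no nonzero
homomorphism from $B$. A $K$-point of $\bPic_C$ is a rational map from $V$ to a
torsor under this Jacobian. Such a map extends to a morphism because $V$ is
smooth, and it is therefore constant. Thus $\bPic_C(K)=\ZZ\cdot\Theta$.

Finally, $j(E)$ has a pole at $v_0$, so varying $v_0$ yields infinitely many
values of $j(E)$. A curve of genus at least $2$ has only finitely many
involutions. Hence the curves $C$ fall into infinitely many geometric
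isomorphism classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $K=\QQ$ and $r=1$ in Theorem \ref{thm:main}. Then
$\Pic(C)=\ZZ\cdot\omega_C$, so the degree of every divisor and of every map to
$\PP^1$ is a multiple of $2g-2$. A pencil of canonical divisors gives a map of
degree at most $2g-2$, and (1) follows.

For (2), let $R$ be the canonical ring, which is a noetherian domain. Each
closed point $P$ of $C$ is the divisor of a homogeneous element $h_P\in R$, and
every nonzero homogeneous element is a scalar times a product of these.
Restriction to $P$ embeds $R/(h_P)$ in a polynomial ring over the residue field
of $P$, so $h_P$ is prime. Inverting all the $h_P$ gives a Laurent polynomial
ring in one variable over $\QQ(C)$, which is factorial. By Nagata's criterion,
$R$ is factorial.
\end{proof}

\begin{rem}\label{rem:sha}
For a curve of genus $g$ over a number field, the torsor $\bPic^{g-1}_C$ has
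points over every completion \cite{Li,PS}. For the curves of Theorem
\ref{thm:main} with $r=1$, it is therefore an element of order exactly $2$ in
the Tate--Shafarevich group of the Jacobian. For general $r$ our curves have
index $(2g-2)/r$, so the theorem also confirms Clark's conjecture
\cite[Conjecture 2]{Cl2} for $g\geq2$ and even index, in characteristic
different from $2$.
\end{rem}

\begin{rem}
Our method has two limitations. It does not apply in characteristic $2$, and
all the curves it produces are bielliptic; we do not know whether Theorem
\ref{thm:main} holds for curves with geometrically simple Jacobian in every
genus. We have also not considered pointed curves. The generic curve with $k$
marked points has Picard group freely generated by those points and the
canonical class \cite{Sc}. One should not expect an analogue over $\QQ$ for all
$k$, since the weak Lang conjecture implies a bound on the number of rational
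points in terms of the genus \cite{CHM}.
\end{rem}

\begin{thebibliography}{SGA7}

\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{The Picard groups of the
moduli spaces of curves}, Topology \textbf{26} (1987).

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron
models}, Springer, 1990.

\bibitem[CHM]{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of
rational points}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem[Ce]{Ce} K.~\v Cesnavi\v cius, \emph{Poitou--Tate without restrictions
on the order}, Math. Res. Lett. \textbf{22} (2015).

\bibitem[Cl1]{Cl1} P.~L. Clark, \emph{There are genus one curves of every index
over every number field}, J. Reine Angew. Math. \textbf{594} (2006).

\bibitem[Cl2]{Cl2} P.~L. Clark, \emph{On the indices of curves over local
fields}, arXiv:math/0611150.

\bibitem[CL]{CL} P.~L. Clark and A.~Lacy, \emph{There are genus one curves of
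every index over every infinite, finitely generated field}, arXiv:1405.2108.

\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, F.~Scavia and A.~Skorobogatov,
\emph{Zero-cycles on surfaces dominated by products of hyperelliptic curves},
arXiv:2607.18906.

\bibitem[EH]{EH} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the
moduli space of curves of genus $\geq23$}, Invent. Math. \textbf{90} (1987).

\bibitem[Fr]{Fr} A.~Franchetta, \emph{Sulle serie lineari razionalmente
determinate sulla curva a moduli generali di dato genere}, Matematiche
(Catania) \textbf{9} (1954).

\bibitem[GP]{GP} S.~Gajovi\'c and S.~W. Park, \emph{Infinitely many
hyperelliptic curves of small genus and small fixed rank, and of any genus and
rank two}, arXiv:2505.22470.

\bibitem[Ge]{Ge} W.-D. Geyer, \emph{Galois groups of intersections of local
fields}, Israel J. Math. \textbf{30} (1978).

\bibitem[GT]{GT} C.~D. Gonz\'alez-Avil\'es and K.-S. Tan, \emph{A
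generalization of the Cassels--Tate dual exact sequence}, Math. Res. Lett.
\textbf{14} (2007).

\bibitem[HM]{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of
the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem[Ko]{Ko} A.~Kouvidakis, \emph{The Picard group of the universal Picard
varieties over the moduli space of curves}, J. Differential Geom. \textbf{34}
(1991).

\bibitem[Li]{Li} S.~Lichtenbaum, \emph{Duality theorems for curves over
$p$-adic fields}, Invent. Math. \textbf{7} (1969).

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic
curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).

\bibitem[Me]{Me} N.~Mestrano, \emph{Conjecture de Franchetta forte}, Invent.
Math. \textbf{87} (1987).

\bibitem[Mi]{Mi} J.~S. Milne, \emph{Arithmetic duality theorems}, second
edition, BookSurge, 2006.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Prym varieties I}, Contributions to
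analysis, Academic Press, 1974.

\bibitem[PS]{PS} B.~Poonen and M.~Stoll, \emph{The Cassels--Tate pairing on
polarized abelian varieties}, Ann. of Math. \textbf{150} (1999).

\bibitem[Sc]{Sc} S.~Schr\"oer, \emph{The strong Franchetta conjecture in
arbitrary characteristics}, arXiv:math/0203186.

\bibitem[SGA7]{SGA} A.~Grothendieck et al., \emph{Groupes de monodromie en
g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. \textbf{288}, Springer,
1972.

\bibitem[Sh]{Sh} S.~Sharif, \emph{Period and index for higher genus curves},
arXiv:1510.02839.

\bibitem[Wi]{Wi} O.~Wittenberg, \emph{On Albanese torsors and the elementary
obstruction}, Math. Ann. \textbf{340} (2008).

\bibitem[Yu]{Yu} M.~Yu, \emph{Selmer ranks of twists of hyperelliptic curves
and superelliptic curves}, arXiv:1511.07511.

\end{thebibliography}

\end{document}
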